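\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{The Lang--Plaut problem in dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A metric graph is a compact, path-connected metric space of topological dimension one. We construct a quasiconvex metric graph in Hilbert space, of finite length and Assouad dimension one, that has no bi-Lipschitz embedding into any Euclidean space. For each $n\geq 3$, we also construct a compact subset of $\RR^n$ of Assouad dimension one that has no bi-Lipschitz embedding into $\RR^{n-1}$. Consequently, the Lang--Plaut problem has a positive answer exactly for Assouad dimensions less than one.
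\end{abstract}

\maketitle

\section{Introduction}

Following \cite{DEV}, we call a compact, path-connected metric space of topological dimension one a \textit{metric graph}. We show that a metric graph can lie in Hilbert space, have the smallest dimension possible for a curve, and still have no bi-Lipschitz copy in any finite-dimensional Euclidean space.

The dimension in question is the Assouad dimension. A set is \textit{$\rho$-separated} if any two of its points are at distance at least $\rho$. For a metric space $X$ and $0<\rho\leq R$, let $N_X(R,\rho)$ be the supremum of the cardinalities of the $\rho$-separated subsets of $X$ of diameter at most $R$.

\begin{definition}
The \textit{Assouad dimension} of $X$ is the infimum of the numbers $s$ for which there is a constant $C$ with $N_X(R,\rho)\leq C(R/\rho)^s$ for all $0<\rho\leq R$.
\end{definition}

A space is \textit{doubling} exactly when its Assouad dimension is finite. It is \textit{quasiconvex} if any two points are joined by a path whose length is at most a fixed multiple of their distance. Our main theorem is the following.

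\begin{theorem}\label{thm:main}
There is a quasiconvex metric graph $\Gamma\subseteq \ell_2$, of finite length and Assouad dimension one, that admits no bi-Lipschitz embedding into $\RR^k$ for any $k$.
\end{theorem}

The same construction shows that, for one-dimensional subsets of a Euclidean space, it may be impossible to remove even a single coordinate.

\begin{theorem}\label{thm:euclidean}
There is an absolute constant $A$ with the following property. For every $n\geq 3$, there is a compact set $Y\subseteq\RR^n$ that admits no bi-Lipschitz embedding into $\RR^{n-1}$ and satisfies
\begin{equation}\label{eq:thin}
N_Y(R,\rho)\leq A\,\frac{R}{\rho}\Big(1+\log\frac{R}{\rho}\Big)\quad\text{for all } 0<\rho\leq R.
\end{equation}
\end{theorem}

Since $A$ does not depend on $n$, the theorem of Assouad \cite{Assouad} embeds the snowflakes $(Y,|\cdot|^{1/2})$ of all these sets into one Euclidean space. By Naor and Neiman \cite{NN}, one target space even serves for all exponents in $(\frac12,1)$. At the exponent $1$, the required dimension jumps to $n$.

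Theorem \ref{thm:main} marks a limit of the embedding theory of one-dimensional spaces. David, Eriksson-Bique, and Vellis \cite{DEV} proved that every quasiconformal tree, that is, every doubling tree of bounded turning, bi-Lipschitz embeds in a Euclidean space. Geodesic trees and arcs had been treated in \cite{GKL} and \cite{DV}, respectively. As is pointed out in \cite{DEV}, the statement fails for doubling metric graphs of bounded turning, because of the examples of Laakso \cite{Laakso} and Lang and Plaut \cite{LP}. Those examples, however, do not embed in Hilbert space either. It is natural to ask whether this is the only obstruction for graphs. Theorem \ref{thm:main} shows that it is not.

For general spaces, this is the \textit{Lang--Plaut problem} \cite[Question 2.4]{LP} (see also \cite{GKL}): does every doubling subset of Hilbert space admit a bi-Lipschitz embedding into some $\RR^k$? Two kinds of negative results precede ours. First, the analogous statement for subsets of $L_p$ with $p>2$ was disproved by Lafforgue and Naor \cite{LN}; see also Bartal, Gottlieb, and Neiman \cite{BGN}. Second, the problem itself was recently answered in the negative in a preprint of OpenAI \cite{OpenAI}. The set constructed there contains a Euclidean plane, and the proof differentiates the embedding in two independent directions on two-dimensional sheets. To our knowledge, no counterexample of Assouad dimension less than two was known.

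Our proof borrows several ideas. From \cite{Laakso} we take the principle that a map which bends a segment must stretch some part of it. From \cite{OpenAI} we take the periodic repetition of a pattern at a sequence of scales, the maximization of stretch in two directions one after the other, and a pigeonhole argument for the offsets between parallel segments. We also use the viewpoint of \textit{online} embeddings \cite{IMSZ, NR}, in which an adversary presents points one at a time and each must be placed before the next is seen. No result of these papers is needed in the proofs.

The new idea is that the second direction does not have to be present in the space. Our sets are unions of parallel segments. Think of the coordinate along them as time, so that each segment is a point of the cross-section that exists for an interval of time. Near a place where an embedding has almost maximal speed, it must send these segments to almost parallel lines. It therefore assigns a fixed position to each point of the cross-section, and must keep that position while shorter segments appear and disappear nearby. In effect, the embedding is forced to work online. By trying its possible moves at different times, an adversary can search an entire transversal segment by bisection, although only logarithmically many points are present at any moment. We show that such an adversary defeats every attempt to lower the dimension.

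The dimension in Theorem \ref{thm:main} cannot be decreased, and so we obtain the exact range in which the Lang--Plaut problem has a positive answer.

\begin{corollary}
Let $s\geq 0$. Every subset of $\ell_2$ of Assouad dimension at most $s$ admits a bi-Lipschitz embedding into some Euclidean space if and only if $s<1$.
\end{corollary}

\begin{proof}
For $s\geq 1$, use Theorem \ref{thm:main}. The other direction is known, and we recall the argument. Suppose that $X$ has Assouad dimension less than one. A chain of points with steps at most $\rho$ and diameter $R\geq\rho$ contains a $\rho$-separated set whose cardinality is at least a fixed multiple of $R/\rho$. Hence $R\leq C\rho$, with $C$ depending only on $X$. The infimum of those $\rho$ for which two points are joined by such a chain is therefore an ultrametric that is bi-Lipschitz equivalent to the given metric. By Luukkainen and Movahedi-Lankarani \cite{LML}, an ultrametric space of Assouad dimension less than $k$ bi-Lipschitz embeds in $\RR^k$.
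\end{proof}

\subsection{Outline of the paper}
We fix notation and prove an elementary inequality in Section \ref{sec:prelim}. Section \ref{sec:scheme} describes the adversary, in the form of a finite tree of very sparse sets. In Section \ref{sec:spreading}, we spread this tree along a line to obtain finite one-dimensional sets that are hard to embed. Section \ref{sec:proofs} assembles these sets and proves the two theorems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Metric spaces and mappings}
All our spaces are subsets of Hilbert spaces, with the induced metric. For $\Lambda\geq 1$, a map $F$ is a \textit{$\Lambda$-embedding} if
$$ |x-y|\leq |F(x)-F(y)|\leq \Lambda|x-y| \quad\text{for all } x,y \text{ in its domain.}$$
A map is a \textit{bi-Lipschitz embedding} if some multiple of it is a $\Lambda$-embedding for some $\Lambda$. The existence of a $\Lambda$-embedding into $\RR^k$ is unaffected by rescaling the domain. By Tychonoff's theorem, a space has a $\Lambda$-embedding into $\RR^k$ if all of its finite subsets do.

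We write $a\lesssim b$ if $a\leq Cb$ for an absolute constant $C$. In particular, $C$ never depends on $\Lambda$ or on the dimension of the ambient space.

A set $X$ is \textit{$A$-thin} if it satisfies \eqref{eq:thin}. It is \textit{$A$-sparse} if it satisfies the stronger bound
$$ N_X(R,\rho)\leq A\Big(1+\log\frac{R}{\rho}\Big)\quad\text{for all } 0<\rho\leq R.$$
Both properties pass to subsets and to similar copies.

\subsection{Stretch}
The \textit{stretch} of a pair of distinct points $x,x'$ under a map $c$ is the ratio $|c(x)-c(x')|/|x-x'|$. If $x''$ lies on the segment between $x$ and $x'$, then the triangle inequality shows that one of the pairs $x,x''$ and $x'',x'$ has at least the stretch of $x,x'$. The next lemma gives a gain when the image of a chain of points bends more than the chain does.

\begin{lemma}\label{lem:stretch}
Let $c$ be a map between subsets of Euclidean spaces. Let $a=x_0,x_1,\dots,x_r=b$ be distinct points of its domain, and let $0=t_0<t_1<\dots<t_r=1$. Set
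$$ d_h = x_h-(1-t_h)a-t_hb, \qquad z_h = c(x_h)-(1-t_h)c(a)-t_hc(b),$$
and
$$ P = |c(b)-c(a)|^2+\sum_{h=1}^r\frac{|z_h-z_{h-1}|^2}{t_h-t_{h-1}},\qquad Q = |b-a|^2+\sum_{h=1}^r\frac{|d_h-d_{h-1}|^2}{t_h-t_{h-1}}.$$
Then some pair $x_{h-1},x_h$ has stretch at least $\sqrt{P/Q}$.
\end{lemma}

\begin{proof}
We have $x_h-x_{h-1}=(t_h-t_{h-1})(b-a)+(d_h-d_{h-1})$. Take the squared norm, divide by $t_h-t_{h-1}$, and sum. The cross terms cancel because $d_0=d_r=0$. Arguing in the same way for the images, we get
$$ Q=\sum_{h=1}^r\frac{|x_h-x_{h-1}|^2}{t_h-t_{h-1}},\qquad P=\sum_{h=1}^r\frac{|c(x_h)-c(x_{h-1})|^2}{t_h-t_{h-1}}.$$
Thus $P/Q$ is a weighted average of the squared stretches.
\end{proof}

\section{Building a tree of sparse sets}\label{sec:scheme}

Throughout this section and the next, we fix an integer $m\geq 2$ and a number $\Lambda\geq 1$.

\begin{definition}
A \textit{scheme} in $\RR^m$ is a finite rooted combinatorial tree, together with a finite set $S_\nu\subseteq\RR^m$ for each vertex $\nu$, such that $S_\nu\subseteq S_\mu$ whenever $\mu$ is a child of $\nu$. A \textit{$\Lambda$-embedding of the scheme} into $\RR^k$ is a family of $\Lambda$-embeddings $c_\nu\colon S_\nu\to\RR^k$ such that $c_\mu$ extends $c_\nu$ whenever $\mu$ is a child of $\nu$.
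\end{definition}

Different branches of the tree are required to agree only on the sets of their common ancestors. The goal of this section is the following.

\begin{proposition}\label{prop:scheme}
There is a scheme in $\RR^m$ that has no $\Lambda$-embedding into $\RR^{m-1}$, and whose sets all contain $0$, lie in the closed unit ball, and are $A_1$-sparse. Here $A_1$ is an absolute constant.
\end{proposition}

We first choose some constants. Let $\eta=(10\Lambda)^{-m}$, and let $\{w_1,\dots,w_q\}$ be a maximal $\eta$-separated subset of the closed unit ball of $\RR^m$. Comparing volumes, we have
\begin{equation}\label{eq:q}
q\geq \eta^{-m}>(9\Lambda/\eta)^{m-1}.
\end{equation}
Set
$$ \tau=\frac{\eta^2}{64\Lambda^2},\qquad \theta=\frac{2^{-q}\tau}{100},\qquad s_j=\frac12+2^{-j}\tau\quad (1\leq j\leq q).$$
Given $a,b\in\RR^m$ with $\lambda=|a-b|>0$, define
$$ p_{ij}=(1-s_i)a+s_ib+\theta\lambda w_j,\qquad p_j=p_{jj}.$$
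These points are distinct, and they lie in the interior of the closed ball $B$ that has $[a,b]$ as a diameter. By the choice of $\theta$,
\begin{equation}\label{eq:cluster}
\tfrac14\, 2^{-i}\tau\lambda\leq |p_i-p_j|\leq 2\cdot 2^{-i}\tau\lambda\quad\text{for } i<j.
\end{equation}
Thus the displacements $\theta\lambda w_j$ fill out an $m$-dimensional ball, but the points $p_j$ that carry them are strung out like a geometric sequence.

We grow the scheme by two operations. To \textit{add} points at a vertex is to give it a single child, whose set is enlarged by those points. To \textit{branch} over a finite list of options is to give the vertex one child for each option, without changing the set.

The operations are organized in rounds. A \textit{round} starts at a vertex with a set $S$ and a marked pair $a,b\in S$, where $S$ is $\lambda$-separated for $\lambda=|a-b|$. With $p_{ij}$ and $B$ as above, it consists of four steps.
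\begin{enumerate}[(1)]
\item Add the points $p_1,\dots,p_q$.
\item Branch over the ordered pairs $(i,j)$ with $i\neq j$, and then add $p_{ij}$. Call the resulting set $S'$.
\item Branch over the pairs of distinct points $x,x'\in S'\cap B$ for which the segment $[x,x']$ contains no other point of $S'$. Mark the pair $x,x'$.
\item Choose an integer $k\geq 1$ so large that, with $\lambda'=2^{-k}|x-x'|$, the set $S'$ is $\lambda'$-separated and
$$\dist([x,x'],S'\setminus\{x,x'\})\geq\lambda'.$$
Repeat the following $k$ times: add the midpoint of the marked pair, branch over the two halves of the marked segment, and mark the endpoints of the chosen half.
\end{enumerate}
At each final vertex of the round, the marked pair has distance $\lambda'\leq\lambda/2$ and the set is $\lambda'$-separated. A new round can therefore start there. All points added in the round lie in $B$, and so does the new marked pair.

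Begin with a root whose set and marked pair consist of $0$ and one point of norm $1/2$. Carry out $D$ successive rounds along every branch, where $D$ is an integer larger than $\Lambda^2/\theta^2$. This is our scheme.

\begin{lemma}\label{lem:gain}
Suppose that $(c_\nu)$ is a $\Lambda$-embedding of the scheme into $\RR^{m-1}$. If the marked pair at the start of a round has stretch $\kappa$, then the marked pair at some final vertex of that round has stretch at least $\sqrt{\kappa^2+\theta^2}$.
\end{lemma}

\begin{proof}
We descend through the round, and write $c$ for the map at the current vertex. This causes no confusion, since each map extends the previous ones. After step (1), the vectors
$$ z_j=c(p_j)-(1-s_j)c(a)-s_jc(b)\in\RR^{m-1}$$
are defined. We will choose the option in step (2), and a chain from $a$ to $b$ in $S'\cap B$, so that the quantities of Lemma \ref{lem:stretch} satisfy
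\begin{equation}\label{eq:PQ}
P\geq(\kappa^2+16\Lambda^2\theta^2)\lambda^2,\qquad Q\leq(1+5\theta^2)\lambda^2.
\end{equation}
Note that $1/2\leq s_j\leq 3/5$, so that $1/s_i+1/(1-s_j)\leq 5$ for all $i$ and $j$.

\emph{Case 1.} Suppose that $|z_j|>2\Lambda\theta\lambda$ for some $j$. Choose any option in step (2), and use the chain $a,p_j,b$ with parameters $0,s_j,1$. Then
$$P=\kappa^2\lambda^2+\frac{|z_j|^2}{s_j(1-s_j)}\geq\kappa^2\lambda^2+4|z_j|^2,\qquad Q\leq\lambda^2+5\theta^2\lambda^2,$$
and \eqref{eq:PQ} follows.

\emph{Case 2.} Suppose that $|z_j|\leq 2\Lambda\theta\lambda$ for all $j$. A ball of radius $2\Lambda\theta\lambda$ in $\RR^{m-1}$ contains at most $(1+8\Lambda/\eta)^{m-1}$ points that are $(\eta\theta\lambda/2)$-separated. By \eqref{eq:q}, there are $i\neq j$ with
$$|z_i-z_j|<\eta\theta\lambda/2.$$
Choose the option $(i,j)$ in step (2), and put $z'=c(p_{ij})-(1-s_i)c(a)-s_ic(b)$. Since $c$ does not decrease distances,
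$$ |z'-z_i|=|c(p_{ij})-c(p_i)|\geq\theta\lambda|w_j-w_i|\geq\eta\theta\lambda.$$
Hence $|z'-z_j|\geq\eta\theta\lambda/2$. Use the chain from $a$ to $b$ whose two interior points are $p_j$ and $p_{ij}$, with parameters $s_j$ and $s_i$, taken in increasing order of the parameters. Both points have the same displacement $\theta\lambda w_j$, so the middle link contributes nothing to the sum in $Q$, and $Q\leq\lambda^2+5\theta^2\lambda^2$. On the other hand, $|s_i-s_j|\leq\tau$, and the middle link gives
$$ P\geq\kappa^2\lambda^2+\frac{(\eta\theta\lambda/2)^2}{\tau}=(\kappa^2+16\Lambda^2\theta^2)\lambda^2.$$
This proves \eqref{eq:PQ} in the second case.

Since $\kappa\leq\Lambda$ and $\theta\leq 1$, we have $(\kappa^2+\theta^2)(1+5\theta^2)\leq\kappa^2+11\Lambda^2\theta^2$. By \eqref{eq:PQ} and Lemma \ref{lem:stretch}, some pair of points of $S'\cap B$ has stretch at least $\sqrt{\kappa^2+\theta^2}$. Divide the segment between them at the points of $S'$ that it contains. One of the resulting pairs has at least the same stretch, and it is an option in step (3). Choose it. In step (4), each time a midpoint has been added, choose a half whose stretch is at least that of the whole.
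\end{proof}

\begin{lemma}\label{lem:sparse}
Every set of the scheme lies in the closed unit ball and is $A_1$-sparse, for an absolute constant $A_1$.
\end{lemma}

\begin{proof}
Fix a branch from the root to a leaf. Let $U_0$ be the set at the root and, for $1\leq k\leq D$, let $U_k$ be the set of points added along this branch in round $k$. Let $\lambda_k$ be the distance of the marked pair after $k$ rounds. Then $\lambda_0=1/2$, $\lambda_k\leq\lambda_{k-1}/2$, and
\begin{equation}\label{eq:separated}
U_0\cup\dots\cup U_k \text{ is $\lambda_k$-separated.}
\end{equation}
The ball $B$ of round $k$ has radius $\lambda_{k-1}/2$, and it contains both $U_k$ and the center of the next ball. Summing a geometric series, we see that $U_k\cup\dots\cup U_D$ lies within distance $\lambda_{k-1}$ of the center of this ball. Taking $k=1$ gives the first claim. In general,
\begin{equation}\label{eq:tail}
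\diam(U_k\cup\dots\cup U_D)\leq 2\lambda_{k-1}.
\end{equation}

Let $Z$ be a $\rho$-separated set of diameter at most $R$, where $\rho\leq R$. We first show that each single $U_k$ is $A_0$-sparse, for an absolute constant $A_0$. By \eqref{eq:cluster}, every point $p_i\in Z$, except the one of largest index, satisfies $\rho/2\leq 2^{-i}\tau\lambda\leq 4R$. Step (2) adds only one point. The $h$-th midpoint in step (4) is at distance at least $2^{-h}|x-x'|$ from the earlier midpoints, and at most $2^{-h}|x-x'|$ from the later ones. So every midpoint in $Z$, except the first and the last, satisfies $\rho\leq 2^{-h}|x-x'|\leq R$. Together these give
\begin{equation}\label{eq:oneround}
\card(Z\cap U_k)\leq A_0\Big(1+\log\frac R\rho\Big).
\end{equation}

Now consider all the rounds. The set $U_0$ has two points. By \eqref{eq:separated}, the rounds with $\lambda_k>R$ contribute at most one point of $Z$ in total. By \eqref{eq:tail}, the same holds for the rounds with $2\lambda_{k-1}<\rho$. The remaining rounds are consecutive, and their number is $\lesssim 1+\log(R/\rho)$. For the first and last of them, use \eqref{eq:oneround}. Each of the others satisfies $\rho/2\leq\lambda_k<\lambda_{k-1}\leq R$. For these, \eqref{eq:separated}, \eqref{eq:tail}, and the sparseness of $U_k$ give
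$$\card(U_k)\leq A_0\Big(1+\log\frac{2\lambda_{k-1}}{\lambda_k}\Big).$$
The terms $\log(\lambda_{k-1}/\lambda_k)$ telescope, with sum at most $\log(2R/\rho)$. Thus the set at the leaf is $A_1$-sparse, and every set of the scheme is contained in the set at some leaf.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:scheme}]
If the scheme had a $\Lambda$-embedding into $\RR^{m-1}$, then $D$ applications of Lemma \ref{lem:gain} would produce a pair with stretch at least $\theta\sqrt D>\Lambda$. This is impossible. The other properties follow from Lemma \ref{lem:sparse}.
\end{proof}

\begin{remark}\label{rmk:approximate}
Proposition \ref{prop:scheme} is stable under small errors. Namely, there is an $\epsilon>0$ for which no family of maps $c_\nu\colon S_\nu\to\RR^{m-1}$ satisfies both
\begin{equation}\label{eq:approx1}
|y-y'|-\epsilon\leq|c_\nu(y)-c_\nu(y')|\leq\Lambda|y-y'|\quad\text{for all } y,y'\in S_\nu
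\end{equation}
and
\begin{equation}\label{eq:approx2}
|c_\mu(y)-c_\nu(y)|\leq\epsilon\quad\text{for all } y\in S_\nu \text{ and all children $\mu$ of $\nu$.}
\end{equation}
Indeed, suppose that such families existed for a sequence $\epsilon\to0$. Translate each family so that its root map fixes $0$. There are finitely many values and they stay bounded, so a subsequence converges to a $\Lambda$-embedding of the scheme.
\end{remark}

\section{Spreading the tree along a line}\label{sec:spreading}

We now turn the scheme into a single subset of $\RR^{m+1}=\RR\times\RR^m$. We write points as $(t,y)$, and call a segment \textit{horizontal} if it is parallel to the $t$-axis. This section proves the following finite version of Theorem \ref{thm:euclidean}.

\begin{proposition}\label{prop:finite}
There is a finite $A_2$-thin subset of $\RR^{m+1}$ that has no $\Lambda$-embedding into $\RR^m$. Here $A_2$ is an absolute constant.
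\end{proposition}

Fix the scheme of Proposition \ref{prop:scheme} and the number $\epsilon$ of Remark \ref{rmk:approximate}. Given sets lying over intervals $[0,T_1],\dots,[0,T_k]$ of the $t$-axis, their \textit{concatenation} is obtained by translating them in $t$ so that these intervals follow one another and fill $[0,T_1+\dots+T_k]$, and taking the union.

Working from the leaves to the root, we define for each vertex $\nu$ a \textit{block} $B_\nu$ over an interval $[0,P_\nu]$ and a set $G_\nu$ over an interval $[0,T_\nu]$.
\begin{enumerate}[(i)]
\item If $\nu$ is a leaf, then $P_\nu=20\Lambda$ and $B_\nu=[0,P_\nu]\times S_\nu$.
\item Otherwise, $B_\nu$ is the concatenation of the sets $G_\mu$ for the children $\mu$ of $\nu$, and $P_\nu=\sum_\mu T_\mu$.
\item In both cases, $G_\nu$ is the concatenation of $K_\nu$ copies of $B_\nu$, and $T_\nu=K_\nu P_\nu$. Here $K_\nu$ is an integer with
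\begin{equation}\label{eq:K}
K_\nu\geq 12\Lambda^2\epsilon^{-2}P_\nu\card(S_\nu).
\end{equation}
\end{enumerate}
Since the sets of the scheme increase along branches, $G_\nu$ contains $[0,T_\nu]\times S_\nu$. Write $G$ and $T$ for the set and the length at the root. Then $G$ contains $[0,T]\times\{0\}$. Moreover, $[0,T]$ is tiled by closed intervals $I$ of length $20\Lambda$, and $G$ is a union of sets $I\times S_\nu$, with one leaf $\nu$ for each tile $I$.

The next lemma says that an embedding of $G$ cannot have both average velocity $u$ and speed at most $|u|$.

\begin{lemma}\label{lem:comb}
There is no $\Lambda$-embedding $F\colon G\to\RR^m$ for which some $u\in\RR^m$ with $1\leq|u|\leq\Lambda$ satisfies both of the following conditions:
\begin{enumerate}[(a)]
\item $|\partial_tF|\leq|u|$ almost everywhere on each horizontal segment in $G$;
\item $|F(t,y)-tu|\leq3\Lambda$ for all $(t,y)\in G$.
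\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $F$ and $u$ exist. By (a), we have $|\partial_tF-u|^2\leq2\langle u,u-\partial_tF\rangle$ almost everywhere. Integrating and using (b), we find that every horizontal segment $I\times\{y\}\subseteq G$, however long, satisfies
\begin{equation}\label{eq:energy}
\int_I|\partial_tF(t,y)-u|^2\,dt\leq 2|u|\cdot6\Lambda\leq12\Lambda^2.
\end{equation}

Consider one of the copies of $G_\nu$ used in building $G$. Sum \eqref{eq:energy} over its full-length segments with $y\in S_\nu$. One of its $K_\nu$ blocks lies over an interval $W_\nu$, of length $P_\nu$, such that
$$\sum_{y\in S_\nu}\int_{W_\nu}|\partial_tF(t,y)-u|^2\,dt\leq\frac{12\Lambda^2\card(S_\nu)}{K_\nu}\leq\frac{\epsilon^2}{P_\nu},$$
where we used \eqref{eq:K}. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:straight}
|F(t,y)-F(t',y)-(t-t')u|\leq\epsilon\quad\text{for all } t,t'\in W_\nu \text{ and } y\in S_\nu.
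\end{equation}
This block contains a copy of $G_\mu$ for every child $\mu$ of $\nu$, and we may repeat the argument in each of these copies. Starting from the root, we thus choose an interval $W_\nu$ satisfying \eqref{eq:straight} for every vertex $\nu$, with $W_\mu\subseteq W_\nu$ whenever $\mu$ is a child of $\nu$.

Let $t_\nu$ be the midpoint of $W_\nu$, and let $\pi$ be the orthogonal projection of $\RR^m$ onto $u^\perp\cong\RR^{m-1}$. Define
$$c_\nu(y)=\pi(F(t_\nu,y))\quad\text{for } y\in S_\nu.$$
Since $\pi(u)=0$, the bound \eqref{eq:straight} implies \eqref{eq:approx2}. The upper bound in \eqref{eq:approx1} is clear. For the lower bound, fix $y,y'\in S_\nu$ and write
$$F(t_\nu,y)-F(t_\nu,y')=c_\nu(y)-c_\nu(y')+su,\qquad s\in\RR.$$
Then $|s|\leq|su|\leq\Lambda|y-y'|\leq2\Lambda$. As $P_\nu\geq20\Lambda$, the point $t_\nu+s$ lies in $W_\nu$. By \eqref{eq:straight},
$$|c_\nu(y)-c_\nu(y')|\geq|F(t_\nu,y)-F(t_\nu+s,y')|-\epsilon\geq|y-y'|-\epsilon.$$
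The family $(c_\nu)$ therefore contradicts Remark \ref{rmk:approximate}.
\end{proof}

To force conditions (a) and (b), we place small copies of $G$ along every horizontal segment, including the segments of the copies themselves. Let $\Sigma=\bigcup_\nu S_\nu$, let $M=\card(\Sigma)$, and let $\sigma\leq 1/2$ be the least distance between distinct points of $\Sigma$. Define scales by
\begin{equation}\label{eq:scales}
r_1=1,\qquad r_{j+1}=\frac{\sigma}{80}\exp(-M^{j+1})\,r_j.
\end{equation}
Let $\widetilde G=G+(T\ZZ\times\{0\})$ be the periodic extension of $G$. It contains the whole $t$-axis.

An \textit{address} is a sequence $\omega=(y_j)_{j\geq1}$ in $\Sigma$ with only finitely many non-zero terms. For an address $\omega$, set
$$ y_\omega=\sum_{j\geq 1}r_jy_j,\qquad I_\omega=\{t\in[0,1]:(t/r_j,y_j)\in\widetilde G\text{ for all } j\}.$$
Each $I_\omega$ is a finite union of closed intervals and points, and the zero address has $I_\omega=[0,1]$. Finally, let
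$$X=\bigcup_\omega I_\omega\times\{y_\omega\}\subseteq\RR^{m+1}.$$

\begin{lemma}\label{lem:noembedding}
The set $X$ has no $\Lambda$-embedding into $\RR^m$.
\end{lemma}

\begin{proof}
Suppose that $f\colon X\to\RR^m$ is a $\Lambda$-embedding. Let $\alpha$ be the supremum of $|\partial_tf(t,y_\omega)|$ over all addresses $\omega$ and all interior points $t$ of $I_\omega$ at which this derivative exists. Then $1\leq\alpha\leq\Lambda$. Choose $\omega$ and an interior point $t_0$ of $I_\omega$ at which the derivative $u_0$ exists and satisfies $|u_0|>\alpha-1/T$. Set $u=\alpha u_0/|u_0|$, so that $|u|=\alpha$ and $|u-u_0|<1/T$.

For each $j$, choose $t_j\in r_jT\ZZ$ with $t_0\in[t_j,t_j+r_jT]$. If $j$ is large, this interval lies in $I_\omega$ and the $j$-th term of $\omega$ is zero. In that case, for every $(t,y)\in G$, the point $(t_j+r_jt,\,y_\omega+r_jy)$ belongs to $X$. Its address is obtained from $\omega$ by changing the $j$-th term to $y$. We may therefore define a $\Lambda$-embedding $F\colon G\to\RR^m$ by
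$$F(t,y)=\frac{f(t_j+r_jt,\,y_\omega+r_jy)-f(t_j,y_\omega)}{r_j}.$$

By the definition of $\alpha$, this map satisfies condition (a) of Lemma \ref{lem:comb}. By differentiability at $t_0$, we may take $j$ so large that $|F(t,0)-tu_0|\leq1$ for all $t\in[0,T]$. Then, for $(t,y)\in G$,
$$|F(t,y)-tu|\leq|F(t,y)-F(t,0)|+|F(t,0)-tu_0|+T|u-u_0|\leq\Lambda+2.$$
So (b) holds as well, which contradicts Lemma \ref{lem:comb}.
\end{proof}

\begin{lemma}\label{lem:thin}
The set $X$ is $A_2$-thin, for an absolute constant $A_2$.
\end{lemma}

\begin{proof}
Let $Z\subseteq X$ be $\rho$-separated with diameter at most $R$, where $\rho\leq R$. Its projection to the $t$-axis is covered by at most $3R/\rho$ intervals of length $\rho/2$. It suffices to show that the part $Z'$ of $Z$ over one such interval $I$ has $\lesssim1+\log(R/\rho)$ points.

Choose an address for each point of $Z'$. The corresponding vectors $y_\omega$ are pairwise at distance at least $\rho/2$. Let $J\geq0$ be the number of indices $j$ with $r_j\geq\rho/20$. Since $\sum_{j>J}r_j\leq2r_{J+1}<\rho/10$, the truncated sums $\sum_{j\leq J}r_jy_j$ are pairwise at distance at least $\rho/4$ and at most $2R$. In particular, a point of $Z'$ is determined by the first $J$ terms of its address. If $J=0$, then $Z'$ has at most one point. Otherwise there are two cases.

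\emph{Case 1.} Suppose that two of the addresses first differ at an index $j<J$. Their truncated sums are at distance at least $\sigma r_j-4r_{j+1}\geq\sigma r_j/2$. Hence $\sigma r_{J-1}\leq4R$. Using $\rho\leq20r_J$ and \eqref{eq:scales}, we get
$$\frac R\rho\geq\frac{\sigma r_{J-1}}{80r_J}=\exp(M^J).$$
Therefore $\card(Z')\leq M^J\leq\log(R/\rho)$.

\emph{Case 2.} Suppose that all the addresses agree at the indices $j<J$. Their $J$-th terms then form a $(\rho/4r_J)$-separated set of diameter at most $2R/r_J$. The interval $r_J^{-1}I$ has length at most $10$, so it meets at most two of the tiles of length $20\Lambda$ underlying $\widetilde G$. Thus the $J$-th terms lie in the union of two sets of the scheme. These are $A_1$-sparse, and so $\card(Z')\leq2A_1(1+\log(8R/\rho))$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
By Lemma \ref{lem:noembedding} and the compactness principle recalled in Section \ref{sec:prelim}, some finite subset of $X$ has no $\Lambda$-embedding into $\RR^m$. It is $A_2$-thin by Lemma \ref{lem:thin}.
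\end{proof}

\section{Construction of the graph and proofs of Theorems \ref{thm:main} and \ref{thm:euclidean}}\label{sec:proofs}

We no longer fix $m$ and $\Lambda$. Our first task is to collect a sequence of the finite sets from Proposition \ref{prop:finite} into one compact set. In what follows, a \textit{$2^{-j}$-net} is a maximal $2^{-j}$-separated subset.

\begin{lemma}\label{lem:assembly}
Let $Y_1,Y_2,\dots$ be non-empty finite $A_2$-thin subsets of a Hilbert space $H\neq\{0\}$. Then there is a countable compact set $Y\subseteq H$, of diameter at most $1$, that contains a similar copy of each $Y_k$ and is $A$-thin for an absolute constant $A$. Moreover, if $V_j$ is a $2^{-j}$-net in $Y$ for each $j\geq0$, then
\begin{equation}\label{eq:length}
\sum_{j\geq0}2^{-j}\card(V_j)<\infty.
\end{equation}
\end{lemma}

\begin{proof}
Fix a unit vector $e$. Let $Y_k'$ be a similar copy of $Y_k$ that contains $4^{-k}e$ and has diameter at most $4^{-k}/(10\card(Y_k))$. Set $Y=\{0\}\cup\bigcup_kY_k'$. This set is countable and compact, and its diameter is at most $1$. Furthermore,
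$$\dist(Y_k',Y\setminus Y_k')\geq\tfrac12\, 4^{-k},\qquad \diam\Big(\{0\}\cup\bigcup_{i\geq k}Y_i'\Big)\leq2\cdot4^{-k}.$$

Let $Z\subseteq Y$ be $\rho$-separated with diameter at most $R$, where $\rho\leq R$. If $Z$ meets some $Y_k'$ with $4^{-k}>2R$, then $Z\subseteq Y_k'$, and the thinness of $Y_k$ applies. Suppose that it does not. The origin and the sets $Y_k'$ with $4^{-k}<\rho/2$ contain at most one point of $Z$ in total. Each $Y_k'$ with $\rho/2\leq4^{-k}\leq2R$ contains at most
$$2A_2\,\frac{4^{-k}}{\rho}\Big(1+\log\frac{4R}\rho\Big)$$
points of $Z$. Summing over $k$ proves that $Y$ is $A$-thin.

For \eqref{eq:length}, note that the origin and the sets $Y_k'$ with $4^{-k}<2^{-j-1}$ contain at most one point of $V_j$ in total. Any other $Y_k'$ contains at most one point of $V_j$ if $2^{-j}>\diam(Y_k')$, and at most $\card(Y_k)$ points otherwise. The sum in \eqref{eq:length} is therefore at most
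$$2+\sum_{k\geq1}\big(4\cdot4^{-k}+2\card(Y_k)\diam(Y_k')\big)<\infty.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:euclidean}]
Let $Y_k\subseteq\RR^n$ be the set given by Proposition \ref{prop:finite} with $m=n-1$ and $\Lambda=k$, and let $Y\subseteq\RR^n$ be given by Lemma \ref{lem:assembly}. Then $Y$ satisfies \eqref{eq:thin}. A bi-Lipschitz embedding of $Y$ into $\RR^{n-1}$ would give a $k$-embedding of $Y_k$ into $\RR^{n-1}$ for all large $k$, which is impossible.
\end{proof}

For Theorem \ref{thm:main}, we must also connect the set without raising its dimension. We use a form of the hyperbolic filling of \cite{BP}, realized inside Hilbert space; see \cite{GT} for a related way of making a doubling space geodesic.

\begin{lemma}\label{lem:filling}
Let $Y\subseteq\ell_2$ be a set as in the conclusion of Lemma \ref{lem:assembly}. Then $Y\times\{0\}$ is contained in a compact, quasiconvex set $\Gamma\subseteq\ell_2\oplus\ell_2$ of finite length such that
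\begin{equation}\label{eq:graphcount}
N_\Gamma(R,\rho)\lesssim\frac R\rho\Big(1+\log\frac R\rho\Big)^2\quad\text{for all } 0<\rho\leq R.
\end{equation}
\end{lemma}

\begin{proof}
Identify $Y$ with $Y\times\{0\}$, and choose nets $V_j$ for $j\geq 0$. Let $\{e_{x,j}:j\geq0,\ x\in V_j\}$ be an orthonormal family in the second copy of $\ell_2$. The \textit{vertices} are the points
$$v_{x,j}=(x,2^{-j}e_{x,j}).$$
Join distinct vertices $v_{x,j}$ and $v_{x',j'}$ with $j\leq j'$ by a straight \textit{edge of level $j$} whenever $j'\leq j+1$ and $|x-x'|\leq3\cdot2^{-j}$. Let $\Gamma$ be the union of $Y$ and all the edges.

Define the \textit{height} $h(p)$ of a point $p\in\Gamma$ to be the norm of its second component. An edge of level $j$ has length comparable to $2^{-j}$, and all of its points have height comparable to $2^{-j}$. It lies within distance $\lesssim2^{-j}$ of $Y$. Each level has finitely many edges, so $\Gamma$ is compact. Since $Y$ is $A$-thin, each vertex lies on $\lesssim1$ edges. As $Y$ is countable, \eqref{eq:length} shows that $\Gamma$ has finite length.

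Given $y\in Y$, choose $x_j\in V_j$ with $|x_j-y|<2^{-j}$ for each $j$. Consecutive vertices $v_{x_j,j}$ are joined by edges, and they converge to $y$. Thus $y$ is joined to $v_{x_j,j}$ by a path in $\Gamma$ of length $\lesssim2^{-j}$. This has two consequences. First, every $p\in\Gamma$ is joined to a point of $Y$ by a path of length $\lesssim h(p)$. Second, any $y,y'\in Y$ are joined by a path of length $\lesssim|y-y'|$. Indeed, if $2^{-j-1}<|y-y'|\leq2^{-j}$, then the vertices of level $j$ chosen for $y$ and $y'$ are equal or joined by an edge.

We now prove quasiconvexity. Let $p,p'\in\Gamma$. If they lie on a common edge, there is nothing to show. Suppose next that they lie on two edges with one common endpoint $v$. If $v_{x,j}$ is the other endpoint of the edge containing $p$, then comparing the $e_{x,j}$-coordinates of $p$ and $p'$ gives $|p-v|\lesssim|p-p'|$. Likewise $|p'-v|\lesssim|p-p'|$, and we may use the path through $v$. In all remaining cases, the second components of $p$ and $p'$ are orthogonal, and so
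\begin{equation}\label{eq:orthogonal}
|p-p'|\geq\max\{h(p),h(p')\}.
\end{equation}
The two consequences above then give a path from $p$ to $p'$ of length $\lesssim|p-p'|$.

It remains to prove \eqref{eq:graphcount}. Let $Z\subseteq\Gamma$ be $\rho$-separated with diameter at most $R$. Choose an absolute constant $c>0$ such that every point of height at most $c\rho$ lies within distance $\rho/4$ of $Y$. We divide $Z$ into three parts according to height.

The points of height at most $c\rho$ give rise to a $(\rho/2)$-separated subset of $Y$, with the same cardinality and diameter at most $2R$. Their number is $\lesssim(R/\rho)(1+\log(R/\rho))$.

By \eqref{eq:orthogonal}, any two points of $Z$ of height greater than $R$ lie on edges that have a common endpoint. All such points therefore lie on $\lesssim1$ edges, and their number is $\lesssim R/\rho$.

The other points lie on edges of levels $j$ with $\rho\lesssim2^{-j}\lesssim R$. There are $\lesssim1+\log(R/\rho)$ such levels. For each of them, the thinness of $Y$ shows that $\lesssim2^jR(1+\log(R/\rho))$ edges of level $j$ meet $Z$. Each of these edges contains $\lesssim2^{-j}/\rho$ points of $Z$. Multiplying the three bounds gives \eqref{eq:graphcount}.
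\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $k\geq1$, let $Y_k\subseteq\RR^{k+2}\subseteq\ell_2$ be the set given by Proposition \ref{prop:finite} with $m=k+1$ and $\Lambda=k$. Apply Lemma \ref{lem:assembly} and then Lemma \ref{lem:filling} to obtain $\Gamma\subseteq\ell_2\oplus\ell_2\cong\ell_2$. This set is compact and quasiconvex, and it has finite length. It contains a segment, so its topological dimension is one, and by \eqref{eq:graphcount} its Assouad dimension is also one.

Suppose that $\Gamma$ had a $\Lambda$-embedding into $\RR^n$, for some $\Lambda$ and $n$. Choose an integer $k\geq\max\{\Lambda,n\}$. Since $\Gamma$ contains a similar copy of $Y_k$, we would obtain a $k$-embedding of $Y_k$ into $\RR^{k+1}$. This contradicts the choice of $Y_k$.
\end{proof}

\end{document}
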